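# Symplectic mapping class groups of ADE Milnor fibres and of the cubic surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the compactly supported symplectic mapping class group of the Milnor fibre of every simple surface singularity is the corresponding Artin group, and that every Lagrangian sphere in the fibre is Hamiltonian isotopic to a vanishing cycle. We also determine the weak homotopy type of the symplectomorphism group of the monotone cubic surface.

## 1. Introduction

Let $\Gamma$ be an ADE diagram and $F_\Gamma$ the Milnor fibre of the simple surface singularity of type $\Gamma$. It is the plumbing of copies of $T^*S^2$ along $\Gamma$. Symplectic monodromy, studied by Arnold [Ar], gives a homomorphism
$$\rho:\mathrm{Art}_\Gamma\longrightarrow\pi_0\mathrm{Symp}_c(F_\Gamma)$$
that sends the standard generators to the Dehn twists in the core spheres. The basic question is whether $\rho$ accounts for the whole group.

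**Previous results.** The map $\rho$ is injective. This is due to Khovanov–Seidel [KS] in type $A$. In general it follows from Brav–Thomas [BT]; see Gong–Wang–Xue [GWX, Theorem D], who also bound the entropy of the classes in its image.

Surjectivity was known in type $A$, by Seidel [Se1] for $A_1$ and by Evans [Ev] and Wu [Wu] for $A_n$. Lagrangian spheres were classified in type $A$ by Wu, following Hind [Hi]. Buck [Bu] treated cyclic quotient T-singularities.

For monotone del Pezzo surfaces, the symplectomorphism group was known in degree at least four; see [Ev] and its references. Li–Li–Wu [LLW] computed the symplectic Torelli groups of positive rational surfaces of types $\mathbb A$ and $\mathbb D$. In type $\mathbb E$, which begins with the cubic surface, they proved generation by Dehn twists in unspecified spheres and asked whether the group is finitely generated.

**New results.**

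**Theorem A.** *For every ADE diagram, $\rho:\mathrm{Art}_\Gamma\to\pi_0\mathrm{Symp}_c(F_\Gamma)$ is an isomorphism.*

**Theorem B.** *Every Lagrangian sphere in $F_\Gamma$ is Hamiltonian isotopic to the image of a core sphere under a product of Dehn twists in core spheres and their inverses.*

By Ritter [Ri], every closed connected exact Lagrangian in $F_\Gamma$ is a sphere, so Theorem B covers all of them. Theorem A shows that the entropy bound of [GWX, Theorem D] applies to every compactly supported symplectomorphism. For simple surface singularities it also answers the question of Keating–Smith–Wemyss [KSW] whether monodromy splits.

**Theorem C.** *Let $X$ be a smooth cubic surface with its monotone symplectic form, and let $\mathcal M$ be the homotopy quotient of the space of smooth cubic surfaces by $PGL_4(\mathbb C)$. Then $\mathcal M\to B\mathrm{Symp}(X)$ is a weak homotopy equivalence.*

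The space $\mathcal M$ is aspherical [Al]. Hence the components of $\mathrm{Symp}(X)$ are weakly contractible, and $\pi_0\mathrm{Symp}(X)=\pi_1\mathcal M$. Finite presentations of this group are given in [Lo, ABL]. In particular the Torelli group, which has finite index, is finitely presented.

We do not compute the higher homotopy groups of $\mathrm{Symp}_c(F_\Gamma)$, and we do not treat del Pezzo surfaces of degree one or two.

**Method.** We turn a symplectomorphism into a loop of pairs, each consisting of an almost complex structure on the plane and a configuration of points on three concurrent lines. We then deform the loop to an algebraic one by adding one point at a time. The new point must avoid the places where exceptional curves meet a line, and these places move smoothly. For the last point of $E_8$ there is a further forbidden locus, which need not move smoothly. There we move two points at once.

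The comparison of symplectomorphism groups with configuration spaces has precedents in [AKP, LLW]. The topological lemmas are modelled on Nori's [No, Lemma 1.5].

## 2. Tools

We call $J$ *tame* if some symplectic form tames it. We identify homology and cohomology by Poincaré duality. Besides Gromov compactness and positivity of intersections, we use the following facts in dimension four [Gr, MS, We].

**(H1)** A simple holomorphic sphere of class $\beta$ satisfies $\beta^2\ge c_1(\beta)-2$, with equality exactly when it is embedded.

**(H2)** An *exceptional class*, meaning the class of an embedded symplectic $(-1)$-sphere, stays exceptional under deformation. It has a stable genus zero representative for every tame $J$. An embedded holomorphic $(-1)$-sphere is unique in its class and varies smoothly with $J$.

**(H3)** The first-order normal displacement of such a sphere at a given point can be prescribed by varying $J$ in any open set that meets the sphere [MS, §3.4].

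**(H4)** Suppose the class $w$ contains a taming form and $Z$ is an embedded holomorphic curve. Then $w+tZ$ contains a taming form whenever $t\ge0$ and $(w+tZ)\cdot Z>0$. This is the inflation lemma of McDuff and Buse; see [CPP, Lemma 1.1].

**(H5)** The group $\mathrm{Symp}_c(B^4)$ is contractible, and $\mathrm{Symp}(\mathbb P^2)\simeq PU(3)$. A symplectic four-manifold with $H_2=0$ that agrees with the open ball $B^4$ outside a compact set is symplectomorphic to it relative to infinity. For tame $J$ on $\mathbb P^2$, a point and a complex tangent direction determine a unique holomorphic line, which varies smoothly.

**Lemma 1.** *Suppose the end of an almost complex manifold is identified holomorphically with the end of a Stein surface with strictly plurisubharmonic exhaustion $\varphi$. Let $\eta$ be a taming symplectic form that is exact on the end. For small $\epsilon>0$ there is a taming symplectic form of class $\epsilon[\eta]$ that equals $\epsilon\eta$ on a prescribed compact set and $dd^c\varphi$ near infinity. This holds in compact families.*

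*Proof.* Take $c$ large and write $\eta=d\lambda$ on $\{\varphi\ge c\}$. Cut off $\lambda$ within $\{\varphi\ge c+2\}$ to obtain a compactly supported closed form $\eta'$. Choose a convex $f$ that is constant below $c$ and satisfies $f(s)=s$ above $c+1$. Then $\epsilon\eta'+dd^cf(\varphi)$ works. ∎

## 3. A compactification and its lines

Theorems A and B are known in type $A$. Put $(q,r)=(2,n-2)$ for $D_n$, and $(q,r)=(3,n-3)$ for $E_n$.

### 3.1 The surfaces

Let $S$ be the blow-up of $\mathbb P^2$ at a point $o$, with exceptional curve $C$. Let $D_1,D_2,D_3$ be the strict transforms of three lines through $o$, and put $D=C\cup D_1\cup D_2\cup D_3$. Identify each $D_i\setminus C$ with $\mathbb C$ so that three points, one on each line, are collinear exactly when their coordinates sum to zero.

For $0\le k\le r$, put $V_k=\mathbb C^2\times\mathbb C^q\times\mathbb C^k$. For $x=(x_{ij})\in V_k$, let $X_x$ be obtained from $S$ by successively blowing up the points $x_{ij}$ on the strict transforms of the $D_i$. We keep the names $D_i,D$ for strict transforms and write $E_{ij}$ for the total exceptional classes. Then
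$$C^2=-1,\quad D_1^2=-2,\quad D_2^2=-q,\quad D_3^2=-k,\qquad c_1=2C+D_1+D_2+D_3.$$

The orthogonal complement $Q_k$ of the components of $D$ is a negative definite root lattice. Its simple roots are the $E_{ij}-E_{i,j+1}$ and, if $k\ge1$, the class $H-E_{11}-E_{21}-E_{31}$. The lattice $Q_r$ has type $\Gamma$. Let $W$ be its Weyl group.

For a root $\alpha\in Q_k$, the number $\alpha\cdot E_{3k}$ is the coefficient of the last simple root on the third arm. The list of highest roots gives
$$\alpha\cdot E_{3k}\le1,\quad\text{except for the highest root of }E_8,\text{ where it is }2.\tag{1}$$

For small rational $\epsilon>0$, put
$$a=C+(\tfrac12-\epsilon)D_1+(\tfrac1q-\epsilon)D_2+tD_3,\qquad t=\tfrac12-\tfrac1q+3\epsilon.$$
For every $k\le r$, the class $a$ pairs positively with each component of $D$. Its smallest coefficient is $t$.

### 3.2 The Milnor fibre

The following description is classical; compare [Pi]. Take $k=r$. The classes $a$ and $la+c_1$, for $l\gg0$, are nef and big. By base point freeness and Kawamata–Viehweg vanishing, a multiple of $a$ contracts exactly the curves disjoint from $D$, in a flat family. The complements of $D$ become affine surfaces $F_x$.

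Scaling the fibres of $S\to C$ makes this family $\mathbb C^*$-equivariant. At $x=0$ the contracted curves are the simple roots, and the action contracts $F_0$ to the resulting singular point. So $F_0\subset\mathbb C^3$ is the weighted homogeneous singularity of type $\Gamma$. The family $F_x$ is pulled back equivariantly from its semiuniversal deformation.

Fix a strictly plurisubharmonic exhaustion $\varphi$ of $\mathbb C^3$ that vanishes at $0$, has positive derivative along weighted rays, and is weighted homogeneous near infinity. Such choices do not affect the Liouville deformation class of the Milnor fibration. For $x$ in a small ball $B_0$ about $0$, all singular points of $F_x$ and all critical points of $\varphi|_{F_x}$ lie inside $K_x=F_x\cap\{\varphi\le1\}$.

Fix $x^0\in B_0$ with $F_{x^0}$ smooth. Put
$$X=X_{x^0},\qquad F=X\setminus D,\qquad\omega=dd^c\varphi,$$
and write $J_0$ for the standard complex structures. The Liouville flow identifies the compactly supported mapping class group of $F$ with that of the compact Milnor fibre $K_{x^0}$. We work with $(F,\omega)$.

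Given $\phi\in\mathrm{Symp}_c(F)$, join $J_0$ to $\phi_*J_0$ by $\omega$-tame structures that are standard near $D$. These structures extend to $X$. Apply Lemma 1 with the potential of a Kähler form of class $a$. It shows that they are tamed by forms on $X$ that are exact on $F$. In particular $\phi$ permutes the exceptional classes of $X$. Taking Dehn twists, we see that $W$ does too.

### 3.3 Lines

A *surface of level $k$* is a closed tame almost complex four-manifold $Y$ with a holomorphic copy of $D$, joined to some $(X_x,D)$, $x\in V_k$, by a family of such pairs. We use that family to identify homology.

An *interior sphere* is a simple holomorphic sphere disjoint from $D$. By (H1) and negative definiteness, it is embedded and its class is a root. Call $Y$ *regular* if it has no interior sphere.

A *line class* is an exceptional class $E$ with $E\cdot D_3=1$ and $E\cdot C=E\cdot D_1=E\cdot D_2=0$. There are finitely many, since $Q_k$ is definite. An embedded holomorphic sphere in such a class is a *line*. It meets $D$ once, transversally, in $D_3\setminus C$.

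**Lemma 2.** *Suppose $Y$ has at most one interior sphere $\Sigma$, and let $E$ be a line class.*

1. *If $Y$ is regular or $E\cdot\Sigma\ge0$, every stable curve of class $E$ is a line.*
2. *If $E\cdot\Sigma=-1$, every such curve is the union of $\Sigma$ and a line of class $E-\Sigma$.*
3. *If $Y$ is regular, or $k=r$ and $[\Sigma]=E_{3,r-1}-E_{3r}$, then the classes $E_{1j},E_{2j}$ also have embedded holomorphic representatives.*

*Proof.* A stable curve of class $E$ is connected and meets $D$. It is not contained in $D$, since that would give $E^2\ge0$. So some component $R$ meets $D$ without lying in it, and $a\cdot R\ge t=a\cdot E$.

Every component pairs nonnegatively with $a$, and positively unless it is interior. Hence $R$ has multiplicity one and $E=R+l\Sigma$ for some $l\ge0$. By (H1),
$$-1\le R^2=-1-2l\,E\cdot\Sigma-2l^2.\tag{2}$$
Together with $R\cdot\Sigma\ge0$, this proves the first two statements.

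For the third, the fibre class $f=D_3+\sum_jE_{3j}$ is now represented by a curve whose components all pair to zero with $f$. So $f$ pairs nonnegatively with every holomorphic curve. Consider a stable curve of class $E_{ij}$ with $i=1,2$. Since $f\cdot E_{ij}=0$ and $f\cdot C=1$, it does not contain $C$. Since $C\cdot E_{ij}=0$, it then contains no component of $D$. Its total intersection with $D$ is one, so it has the form $R+l\Sigma$. Formula (2) gives $l=0$. ∎

**Lemma 3.** *Let $Y$ have level $r$.*

1. *$Y$ is regular if and only if it has a taming form that is exact on $Y\setminus D$.*
2. *An interior sphere $\Sigma$ is the only one if and only if $Y$ has a taming form whose class on $Y\setminus D$ is a multiple of $[\Sigma]$.*

*Proof.* An exact form excludes interior spheres. In the second statement the multiple must be negative, so another interior sphere would have nonpositive area.

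Conversely, let $w$ be a taming class. Repeated small inflations along the components of $D$ show that $w+sa$ is a taming class for all $s\ge0$. The step size is uniform because the areas of these components increase with $s$. If $E$ is a line, then $w+sa+stE$ pairs positively with $E$, so it is a taming class by (H4). Thus the image of the taming cone in $H^2(Y\setminus D;\mathbb R)=Q_r\otimes\mathbb R$ is stable under adding positive multiples of lines.

The projections of the line classes form a finite $W$-invariant set containing a nonzero vector. Since $W$ acts irreducibly and nontrivially, their nonnegative combinations fill $Q_r\otimes\mathbb R$. This proves the first statement.

For the second, work modulo $[\Sigma]$. A line class and its reflection in $\Sigma$ have the same image. By Lemma 2, one of them is represented by a line. ∎

## 4. Families and monodromy

A *marking* of $(Y,D)$ consists of a biholomorphism of $D$ with the standard curve $D\subset S$, and a complex linear identification of the normal bundles of $C$. At the three nodes, the latter must agree with the derivative of the former along $D_i$. We require $J$ to be integrable, and the data holomorphic, near the nodes.

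**Lemma 4.** *Consider two smooth marked families over a compact manifold $B$. In each, let $T$ be $D$, possibly with disjoint chains of holomorphic spheres attached transversally. Suppose the attaching points and self-intersection numbers agree, and both structures are integrable near all nodes.*

*Then there is a family of diffeomorphisms between neighbourhoods of $T$ that preserve $T$ and the markings, are holomorphic near the nodes, and have complex linear derivative along $T$. A given such family over a base point or over $\partial B$ extends over $B$.*

*Proof.* First choose biholomorphisms of the components and complex linear isomorphisms of their normal bundles, holomorphic near the nodes. At a node, the normal isomorphism of each branch must equal the derivative along the other.

Work outwards from $C$. Each new normal isomorphism is prescribed at one point. Taking logarithms shows that its choices form an affine space. Each new biholomorphism has a prescribed 1-jet at one point and at most one further prescribed value. Its choices form a copy of $\mathbb C$ or a point. So the space of these data is contractible.

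Near a node, use holomorphic coordinates in which the branches are the axes and the maps on them are the identity. The data are induced by $(z,w)\mapsto(z\nu(w),w\nu'(z))$, where $\nu,\nu'$ are the normal isomorphisms. Elsewhere use tubular neighbourhoods. These local maps agree on $T$, and the condition on their derivatives is convex. They can therefore be patched by partitions of unity, also relative to given maps. ∎

Given such diffeomorphisms, we can deform the first family of almost complex structures until it equals the second near $T$. The deformation is arbitrarily $C^0$-small, is supported near $T$, and is stationary wherever the structures already agree. In particular it preserves the markings and any given taming forms. We call this *straightening*.

Now take a marked family of regular surfaces of level $r$ over $S^1$, with base fibre $X$. Straighten it to the constant family $X$ near $D$. Lemmas 3 and 1 give exact taming forms on the complements of $D$ that equal $\omega$ near infinity. By convexity we may choose them smoothly, and equal to $\omega$ on the base fibre.

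The link of the singularity is a rational homology sphere, so $H_c^2(F;\mathbb R)\to H^2(F;\mathbb R)$ is injective. Moser's argument therefore gives a monodromy
$$\mu\in\pi_0\mathrm{Symp}_c(F).$$
Every choice can be made relative to the boundary of the parameter space. Hence $\mu$ depends only on the based homotopy class of the marked family, and it respects concatenation. The path from $J_0$ to $\phi_*J_0$ in §3.2 closes up to a family with monodromy $[\phi]$.

**Lemma 5.** *For a based loop of regular algebraic surfaces $X_{x(s)}$, the monodromy $\mu$ lies in the image of $\rho$.*

*Proof.* By scaling, we may take the loop in $B_0$. By definition, $\rho$ is computed from the domains $K_x$, using a symplectic trivialization of their boundary collars over all of $B_0$.

Apply Lemma 1 to $dd^c\varphi$, using the potential of the projective embedding in §3.2. Then straighten and apply Lemma 1 again, as in the definition of $\mu$. All this can be done over the whole of $B_0$. The resulting forms are a constant multiple of $dd^c\varphi$ near $K_x$, and they are symplectic outside $K_x$ even when $F_x$ is singular.

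The exteriors of the $K_x$ thus form a symplectic family over a ball, trivialized at both ends. Each is the product of the link with an interval, so its real $H_c^2$ vanishes. By Moser's argument this family is trivial. The monodromy is therefore that of $K_x$, extended by the identity.

At $x^0$, the segment from the new form to $\omega$ consists of taming forms that are constant multiples of $\omega$ on $K_{x^0}$. So this extension represents the usual monodromy class. ∎

## 5. From symplectomorphisms to configurations

Fix a Kähler form $\sigma$ of class $a$ on $S$. Let $U$ be a closed neighbourhood of $D$ that is the closure of its interior. Let $\mathcal J$ be the space of $\sigma$-tame structures equal to $J_0$ on $U$. The Cayley transform identifies it with a convex open subset of a Fréchet space.

For $m=(J,x)\in\mathcal J\times V_k$, blowing up gives a marked surface $Y_m$ of level $k$. Put
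$$M_k=\{m:Y_m\text{ is regular}\},\qquad M_k^{\rm alg}=M_k\cap(\{J_0\}\times V_k).$$
The set $M_k$ is open by Gromov compactness, since every component of a limit of interior spheres pairs to zero with $a$. Section 4 defines $\mu$ on $\pi_1(M_r)$.

**Proposition 6.** *If $\phi\in\mathrm{Symp}_c(F)$ acts trivially on $H_2(X)$, then $[\phi]\in\mu(\pi_1M_r)$ for sufficiently small $U$.*

*Proof.* Let $Y_s$, $s\in S^1$, be the family associated with $\phi$. By Lemma 2, the classes $E_{ij}$ have disjoint embedded representatives that vary smoothly. Their intersections with $D$ form a loop $x(s)\in V_r$.

Straighten $Y_s$ to $X_{x(s)}$ near $D\cup\bigcup E_{ij}$, and blow down the $E_{ij}$. We obtain a family $S_s$, identified holomorphically with $S$ near $D$. The complements $S_s\setminus D$ are open subsets of $Y_s\setminus D$, so they carry exact taming forms. It remains to identify this family with a loop in $\mathcal J$.

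Apply Lemma 1 with the Fubini–Study potential on $S\setminus D$, and blow down $C$. The result is a symplectic $\mathbb P^2$-bundle over $S^1$, trivialized near the first line. Since $\mathrm{Symp}_c(B^4)$ is connected, this trivialization extends. The family becomes a loop of tame structures on $\mathbb P^2$ that are standard near the first line. Contract this loop over a disc $B$ through such structures.

For $b\in B$, take the three holomorphic lines through $o$ with the original tangent directions, and blow up $o$. This extends $(S_s,D)$ over $B$. The markings extend too, because parametrizations of a sphere with a prescribed 1-jet at one point form an affine space. Straighten the extension to $S$ near $D$, relative to $\partial B$.

Finally, $S\setminus D\cong\mathbb C\times(\mathbb P^1\setminus\{3\text{ points}\})$ has $H^2=H_c^2=0$. Lemma 1, with the potential of $\sigma$, and Moser's argument trivialize the family over $B$. The trivialization is the identity near $D$ and on the base fibre, and it makes every structure $\sigma$-tame. ∎

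**Proposition 7.** *For $0\le k\le r$, the space $M_k$ is connected and $\pi_1(M_k^{\rm alg})\to\pi_1(M_k)$ is surjective.*

We prove this in §§6–7.

*Proof of Theorem A.* Injectivity is [GWX, Theorem D]. Let $\phi\in\mathrm{Symp}_c(F)$. It fixes the components of $D$ in the unimodular lattice $H_2(X)$, so it acts trivially on $Q_r^*/Q_r$. Diagram automorphisms act faithfully on this quotient. Hence $\phi$ acts on $Q_r$ by an element of $W$.

After composing with Dehn twists in core spheres, we may assume that $\phi$ acts trivially on $H_2(X)$. Proposition 6, Proposition 7 and Lemma 5 then put $[\phi]$ in the image of $\rho$. ∎

## 6. Adding one point

Our parameter spaces are open subsets of Fréchet spaces. Call a closed subset *thin* if its complement in every nonempty connected open set is nonempty and connected. Thinness is local and is preserved by finite unions. Graphs of continuous $\mathbb C$-valued functions are thin, as are regular zero sets of smooth ones. Any loop can be homotoped off a thin set.

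**Lemma 8.** *Let $P$ be connected and let $f_1,\dots,f_l:P\to\mathbb C$ be continuous, with thin coincidence set $\Delta=\bigcup_{i\ne j}\{f_i=f_j\}$. Let $N\subset P\times\mathbb C$ be the complement of their graphs.*

*Then $N$ is connected and has a section over $P$. Its fundamental group is generated by loops in that section and loops in the fibre over any chosen point outside $\Delta$. The same holds with an open disc in place of $\mathbb C$.*

*Proof.* A section is $1+\max|f_i|$. Push loops off the preimage of $\Delta$. Over $P\setminus\Delta$ the projection is a fibre bundle with connected fibre and a section, so the claim follows from its homotopy sequence. ∎

For a line class $E$, Lemma 2 defines a smooth function
$$z_E:M_k\to\mathbb C,$$
the coordinate of the point where the line meets $D_3$.

For any class $\beta$, put $\ell_\beta(x)=-\sum(\beta\cdot E_{ij})x_{ij}$. The map $\beta\mapsto\ell_\beta$ is injective on classes orthogonal to $C$ and $D_1$. If an algebraic plane curve misses $o$, Vieta's formula shows that the coordinates of its intersections with the three lines sum to zero. Hence $z_E=\ell_E$ on the algebraic locus.

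Let $\widehat U$ be the preimage of $U$ in $Y_m$. Every line $R\subset Y_m$ satisfies one of the following.

* **(F)** $R\not\subset\widehat U$. By (H3), varying $J$ moves $R\cap D_3$ in any direction while fixing any finite set of other curves.
* **(A)** $R\subset\widehat U$. Then $R$ is algebraic. Every $J\in\mathcal J$ agrees with $J_0$ to infinite order on $U$, so the coordinate of $R\cap D_3$ agrees with $\ell_R(x)$ to first order at $m$.

**Lemma 9.** *For distinct line classes $E,E'$, the set $\{z_E=z_{E'}\}$ is thin in $M_k$.*

*Proof.* If either line satisfies (F), then $z_E-z_{E'}$ is a submersion. Otherwise its derivative is the nonzero linear form $\ell_{E-E'}$. ∎

*Proof of Proposition 7, except for the last step of $E_8$.* At level zero, every root has zero image in $H_2(S)$. Interior spheres therefore occur exactly when two blown-up points coincide. So
$$M_0=\mathcal J\times\mathrm{Conf}_2(\mathbb C)\times\mathrm{Conf}_q(\mathbb C),$$
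and the claim holds.

Consider the blow-up $Y_{m,u}$ of a surface $Y_m$ of level $k-1$. An interior sphere of $Y_m$ lifts to an interior sphere. So does a line through $u$. Conversely, by (1), an interior sphere of $Y_{m,u}$ meets the last exceptional curve zero times or once. Its image is an interior sphere or a line through $u$. Hence
$$M_k=\{(m,u)\in M_{k-1}\times\mathbb C:\ u\ne z_E(m)\text{ for every line class }E\}.\tag{3}$$

Apply Lemmas 8 and 9, using the fibre over a generic algebraic point. That fibre is entirely algebraic. The section sends algebraic points to algebraic points. The claim follows by induction. The choice of base point is immaterial because $M_k^{\rm alg}$ is connected. ∎

## 7. The last step for $E_8$

Let $(q,r)=(3,5)$. Put $P=M_3$ and $N=M_5\subset P\times\mathbb C^2$, with last coordinates $(u,v)$. Write $e=E_{34}$ and $e'=E_{35}$. Let $\delta$ be the class $6C+3D_1+2D_2+D_3$ at level three, pulled back to higher levels. Then $\delta^2=3$, and the highest root of $E_8$ is
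$$\theta=\delta-e-2e'.$$

We write $E$ for line classes at level three and $\Lambda$ for those at level four. Each $\Lambda$ equals $\frac12(\delta-e)+\lambda$, where $\lambda\in Q_4\otimes\mathbb Q$ and $\lambda^2=-\frac32$. By Cauchy–Schwarz, $|\Lambda\cdot\alpha|\le1$ for every root $\alpha\in Q_4$. Also $\Lambda\cdot e\le2$, with equality only for
$$G=\delta-2e.$$

### Step 1. Behaviour at infinity

*The class $G$ is a line class. The function $g=z_G$ satisfies*
$$g(m,u)=\ell_\delta(x)-2u\tag{4}$$
*for large $|u|$, locally uniformly in $m=(J,x)\in P$.*

Contract $C,D_1,D_2$ successively in the algebraic surface $X_x$. The image $\overline D$ of $D_3$ is a cuspidal anticanonical curve of square three, with cusp at $u=\infty$. The surface is thus a weak del Pezzo surface. Its anticanonical model is a cubic surface that is smooth along $\overline D$, and $\overline D$ is the tangent plane section at the cusp.

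As $u\to\infty$, the tangent plane section at $u$ converges to $\overline D$, locally uniformly in $x$. It is eventually an irreducible cubic with a double point at $u$. It misses the cusp, since otherwise it would meet $\overline D$ with total multiplicity at least four.

Its strict transform in $X_{x,u}$ is an embedded sphere of class $G$ inside $\widehat U$. This sphere is holomorphic for every $J\in\mathcal J$, which proves (4).

### Step 2. The forbidden set

Let $Z$ be the complement of $N$ in $P\times\mathbb C^2$. It contains the diagonal $u=v$, and off the diagonal the last two blow-ups commute. So $Z$ is symmetric in $u,v$.

Suppose $(m,u)\in M_4$. As in (3), interior spheres meeting $e'$ once correspond to the equations $v=z_\Lambda(m,u)$. If none of these holds, then $v\ne u$ and $(m,v)\in M_4$. The only remaining possible class is $\theta$. Since $\theta\cdot e=1$, exchanging the blow-ups shows that it occurs exactly when $u=g(m,v)$.

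This description and (4) give a continuous section of $N\to P$. Indeed, take the section $u(m)$ from §6, and then take $v(m)$ real and sufficiently large.

Let $P_1\subset P$ be the set where the $z_E$ are distinct. If $m\in P_1$ and $u=z_E(m)$, then $Y_{m,u}$ has exactly one interior sphere, of class $E-e$. By Lemma 2, each $\Lambda$ still has a unique representing curve, which meets $D$ in one point. Gromov compactness shows that every $z_\Lambda$ extends continuously to $P_1\times\mathbb C$. At $u=z_E(m)$, the curve representing $G$ has components of classes
$$E-e\quad\text{and}\quad\delta-E-e.\tag{5}$$

Over $P_1$, the set $Z$ is therefore the union of the following *branches*:
$$\{u=z_E(m)\},\qquad Z_\Lambda=\{v=z_\Lambda(m,u)\},\qquad Z'=\{u=g(m,v)\}.$$
The symmetry exchanges $Z_G$ and $Z'$. The difficulty is that $g(m,\cdot)$ need not be injective, so $Z'$ need not be a graph over $u$.

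Let $P_2\subset P_1$ be the set where $g(m,z_E(m))\ne z_E(m)$ for all $E$. Its complement is thin, because the difference of the two sides is a submersion. To see this, let $R$ be the second component in (5). If $R$ satisfies (F), move it while fixing $E$. Otherwise the difference is $\ell_{\delta-E}-2z_E$ to first order. If $E$ satisfies (F), move $E$. If not, the derivative is $\ell_{\delta-3E}\ne0$.

### Step 3. Intersections of branches

*Over $P_2$, every point of $Z_G\cap Z'$ has $u=v$ and $(m,u)\in M_4$.*

Suppose $u\ne v$. Membership in $Z_G$ gives a curve of class $\theta'=\delta-2e-e'$. By (5), it is irreducible unless $u=z_E(m)$, when its components have classes $E-e$ and $\delta-E-e-e'$.

Likewise, membership in $Z'$ gives a curve of class $\theta$. It is irreducible unless $v=z_{E'}(m)$, when its components have classes $E'-e'$ and $\delta-E'-e-e'$. If both are reducible, then $E\ne E'$. So the two curves have no common component. This contradicts $\theta\cdot\theta'=-1$.

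Thus $u=v=g(m,u)$. The definition of $P_2$ gives $(m,u)\in M_4$.

*Where $(m,u)$ and $(m,v)$ both lie in $M_4$, the intersection $Z'\cap Z_\Lambda$ is thin in $Z'$.*

Parametrize $Z'$ by $(m,v)$. By Lemma 9, it suffices to find two distinct lines of $Y_{m,v}$ through $u$. One is the line of class $G$. If $u=v$, the last exceptional curve is another.

If $u\ne v$, then $\Lambda\ne e$, and $\Lambda\ne G$ by the first claim. Also $\Lambda\cdot e\ne0$, since $v\ne z_E(m)$ for all $E$. Hence $\Lambda\cdot e=1$. Blowing down $e$ turns the interior sphere $\Lambda-e'$ into a second line through $u$.

### Step 4. Local generation

Write $N_m\subset\mathbb C^2$ for the fibre over $m$. Fix a generic algebraic $m_0\in P_2$. The branches over $m_0$ are then distinct affine lines.

Fix $m\in P_2$. Call a connected open set $O\subset\mathbb C^2$ a *box* if the following holds for every sufficiently small convex neighbourhood $P'$ of $m$. The map
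$$\pi_1(N_{m'}\cap O)\longrightarrow\pi_1\bigl(N\cap(P'\times O)\bigr)\tag{6}$$
is onto for all $m'$ in an open dense subset of $P'$, which contains $m_0$ if $P'$ does.

Here is a sufficient condition. Suppose $O=O_1\times O_2$ in real linear coordinates, with $O_2$ a disc or a plane. Suppose $N\cap(P'\times O)$ is the complement of graphs, with thin coincidence set, over an open subset $P''\subset P'\times O_1$. Suppose each slice of $P''$ over $m'\in P'$ is nonempty, connected, and generates $\pi_1(P'')$.

By Lemma 8, (6) is then onto whenever the slice is not contained in the coincidence set. This condition is open and dense, and it holds at $m_0$. So $O$ is a box.

We claim that finitely many boxes cover $\mathbb C^2$.

* **Points outside $Z'$.** Take a small bidisc. The branches in it are graphs $Z_\Lambda$ and at most one branch $u=z_E(m')$. Remove the latter from the base $P'\times O_1$. The coincidences are thin by Lemma 9, so the criterion applies.
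* **Points outside $Z_G$.** Use the symmetry.
* **Points of $Z_G\cap Z'$.** By Step 3, all branches through the point are smooth and vary smoothly with $m'$. Choose a real linear projection whose kernel is transverse to their finitely many tangent planes. Locally they all become graphs. Their coincidences are thin by Lemma 9 and Step 3.
* **Infinity.** For large $c$, formula (4) shows that over $|u|>c$ the branch $Z'$ is the graph $v=(\ell_\delta(x)-u)/2$. Lemma 9 and Step 3 again give thin coincidences. So $\{|u|>c\}\times\mathbb C$ is a box, and so is its mirror image.

The complement of the last two boxes is compact, which proves the claim.

### Step 5. Gluing

Choose $P'$ small enough for such a finite cover, and choose $m'$ for which (6) is onto in every box. Consider any covering space of $N|_{P'}$. A section over $N_{m'}$ extends uniquely over each $N\cap(P'\times O)$.

These extensions agree. Indeed, if $O'$ is a component of the intersection of two boxes, then $N\cap(P'\times O')$ is connected and meets $N_{m'}$, because all branches and their fibres are thin. So the section extends uniquely over $N|_{P'}$.

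Such points $m'$ are dense in $P'$. Therefore, for any covering of $N|_{P_2}$, its sections over the preimages of open sets form a locally constant sheaf on $P_2$. The stalk at $m_0$ is the set of sections over $N_{m_0}$.

Apply this to the covering associated with the image $I$ of $\pi_1(N_{m_0})$. It has a section over $N_{m_0}$. Continuing this section along a loop whose projection to $P_2$ is null-homotopic shows that the loop lifts to a closed loop. Hence
$$\ker\bigl(\pi_1(N|_{P_2})\to\pi_1(P_2)\bigr)=I.$$

The space $N|_{P_2}$ is connected, and its complement in $N$ is thin. Thus $N$ is connected, and $\pi_1(N)$ is generated by the algebraic fibre $N_{m_0}$ and the section over $P$ from Step 2. Proposition 7 at level three now gives it at level five. This completes the proof of Theorem A. ∎

## 8. Lagrangian spheres

We use the standard conifold surgery in dimension four. Cutting symplectically along the boundary of a small Weinstein neighbourhood replaces a Lagrangian sphere $L$ by a symplectic $(-2)$-sphere $\Sigma$. The same manifold results from a small compactly supported deformation of the form that makes $L$ symplectic, with either orientation; compare [Se2, §1].

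Conversely, a punctured neighbourhood of a symplectic $(-2)$-sphere is a shell in $T^*S^2$, which can be filled with the disc bundle. The space of germs of neighbourhood parametrizations is connected. So this inverse surgery can be done along a path with prescribed choices at its ends.

*Proof of Theorem B.* The class of $L$ is a root, and $W$ is transitive on roots. By Theorem A, it suffices to show that any two Lagrangian spheres $L,L'$ of class $\pm\alpha$, where $\alpha=E_{3,r-1}-E_{3r}$, differ by an element of $\mathrm{Symp}_c(F)$.

Call a surface of level $r$ *nodal* if it has exactly one interior sphere, of class $\alpha$. Cut along $L$. Choose a tame structure that is standard near $D$, integrable near $\Sigma$, and makes $\Sigma$ holomorphic. The cut form has class a multiple of $\alpha$. Lemmas 1 and 3 show that we obtain a nodal surface $Y$.

By Lemma 2, the classes $E_{ij}$ other than $E_{3,r-1}$ have disjoint embedded representatives. Only $E_{3r}$ meets $\Sigma$. Straighten near the union of these curves, $\Sigma$ and $D$, using an algebraic model with $x_{3r}=x_{3,r-1}$.

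Blow down as in Proposition 6. By Lemma 1 and the recognition statement in (H5), the result is $\mathbb P^2$, relative to a neighbourhood of the first line. Join its almost complex structure to $J_0$. The rest of that proof, with an interval in place of the disc, identifies the straightened $Y$ with some $Y_m$. Do the same for $L'$, using a common $U$.

The nodal parameters have $x_{3r}=x_{3,r-1}$ and lie over $M_{r-1}$. Under these conditions, any second interior sphere pairs nonnegatively with $\alpha$. It cannot be the highest root of $E_8$, since $\theta\cdot\alpha=-1$. By (1), it comes from a line through $x_{3,r-1}$. The set of nodal parameters is therefore
$$M_{r-1}\setminus\bigcup_{E\ne E_{3,r-1}}\{z_E=z_{E_{3,r-1}}\}.$$
It is connected by Proposition 7 and Lemma 9.

The two cut surfaces are thus joined by a marked family of nodal surfaces. Straighten this family near $D$, relative to its ends. Lemmas 3 and 1 give taming forms on the complements of $D$ that equal $\omega$ near infinity and have class a multiple of $\alpha$. By convexity, we may take the original cut forms at the ends.

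Perform the inverse surgery along this path. The resulting manifolds are exact, since both pieces are exact and $H^1(\mathbb{RP}^3;\mathbb R)=0$. They are standard near infinity and contain a smooth family of Lagrangian spheres. Moser's argument gives $\phi\in\mathrm{Symp}_c(F)$ and a Lagrangian isotopy from $\phi(L)$ to $L'$. This isotopy is Hamiltonian because $H^1(S^2;\mathbb R)=0$. ∎

## 9. The cubic surface

For $0\le n\le6$, consider tame almost complex structures in the standard deformation class on the $n$-fold blow-up of $\mathbb P^2$. Put $d=9-n$. Call a structure *monotone* if the class $c_1$ contains a taming form. In this section a *line* is any embedded holomorphic $(-1)$-sphere.

**Lemma 10.** *A tame structure is monotone if every nonconstant holomorphic sphere has $c_1>0$.*

*Proof.* The case $n=0$ is immediate. Otherwise let $\mathcal E$ be the finite set of exceptional classes, together with the fibre class when $n=1$. Under the hypothesis none of these classes can split, so each has an embedded representative. They span $H^2$, and $c_1=\sum b_EE$ with all $b_E>0$.

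Let $\mathcal K$ be the open convex cone of taming classes. Choose $w$ maximizing $w^2$ on the compact set $\overline{\mathcal K}\cap\{w\cdot c_1=d\}$. The Hodge index inequality gives $w^2\le d$.

If $w\ne c_1$, some $E\in\mathcal E$ satisfies $w\cdot E>c_1\cdot E$. By (H4), $w+sE\in\overline{\mathcal K}$ for small $s>0$. This increases $w^2/(w\cdot c_1)^2$, a contradiction. So $c_1\in\overline{\mathcal K}$.

By (H4) again, every $c_1+\frac12E$ lies in $\overline{\mathcal K}$. These classes span $H^2$, and $c_1$ is a strictly positive combination of them. Hence $c_1\in\mathcal K$. ∎

**Lemma 11.** *Let $Y$ be the blow-up of $Y'$ at a point $p$ near which the structure is integrable. Suppose $Y'$ has degree at least four. Then $Y$ is monotone if and only if $Y'$ is monotone and $p$ lies on no line.*

*Proof.* Suppose $Y$ is monotone. Taking strict transforms shows that all spheres in $Y'$ have $c_1>0$, and that no line contains $p$. By Lemma 10, it remains to show that $Y'$ is tame.

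Let $\eta$ tame $Y$. Let $\pi$ be the projection of the blown-up coordinate ball onto the exceptional curve $E$. The form $\kappa=\pi^*(\eta|_E)+dd^c|z|^2$ is Kähler, and $\eta-\kappa=d\lambda$ with $\lambda=O(|z|)$. Take a logarithmic cutoff $\chi$ that vanishes near $E$ and has $|z||d\chi|$ small. Then $\kappa+d(\chi\lambda)$ is a taming form equal to $\kappa$ near $E$.

On the punctured ball, $\kappa=dd^ch$ with $h\to-\infty$ at the origin. Replace $h$ by a regularized maximum of $h$ and $|z|^2-c$, with $c$ large. This gives a taming form on $Y'$.

Conversely, suppose $Y'$ is monotone. Then $Y$ is tame. Suppose a simple sphere in $Y$ has class $\beta-lE$ and $c_1\le0$. Put $c=c_1(\beta)$, so that $1\le c\le l$. Adjunction and the Hodge index inequality give
$$c^2-c\le l^2-l\le\beta^2-c+2\le\tfrac14c^2-c+2.$$
Hence $c=1$. Adjunction and parity then give $\beta^2=-1$, so the image is a line through $p$. If there is no such line, Lemma 10 applies. ∎

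*Proof of Theorem C.* Fix a standard homology basis, and let $\mathrm{Symp}_h$ be the homologically trivial symplectomorphism group. By convexity of taming forms and Moser's theorem, $B\mathrm{Symp}_h$ classifies families of monotone structures with this basis.

Call a family *algebraic* if it is the blow-up of a $\mathbb P^2$-bundle with structure group $PGL_3(\mathbb C)$ along $n$ sections in general position. These are the families of marked del Pezzo surfaces. We prove the following by induction on $n\le6$.

> Every monotone family over a ball $B$ that is algebraic near $\partial B$ deforms, relative to $\partial B$, to an algebraic family.

For $n=0$ this is $\mathrm{Symp}(\mathbb P^2)\simeq PGL_3(\mathbb C)$.

For the inductive step, the class $E_n$ is represented by a smooth family of lines. Near $\partial B$, these have holomorphic tubular neighbourhoods coming from charts at the blown-up point. Extend the holomorphic structures on their normal bundles over $B$. Then extend the tubular neighbourhoods with complex linear derivative along the lines. Both spaces of choices are contractible.

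Straighten to these neighbourhoods and blow down. By Lemma 11, we obtain a monotone family $Y'_b$ of degree at least four, with a section $p(b)$ that avoids all lines. By induction, deform $Y'_b$ to an algebraic family. This is a family over $B\times[0,1]$.

In degree at least four, distinct lines satisfy $(E+E')^2\le1$, so $E\cdot E'\le1$. No three lines meet pairwise, since their sum would have square $3>9/4$. The lines therefore form a smoothly varying normal crossing configuration of constant combinatorial type. Their complements form a fibre bundle over $B\times[0,1]$.

By homotopy lifting, $p$ extends to a section of this bundle, stationary over $\partial B$. Over the boundary of $B\times[0,1]$, the structure is already integrable near $p$. Extend the holomorphic charts there to charts with complex linear derivative at $p$, and straighten in small balls disjoint from the lines. The lines do not change. Blowing up $p$ gives the required deformation, by Lemma 11. This completes the induction.

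For $n=6$, the moduli space of marked cubic surfaces therefore maps to $B\mathrm{Symp}_h(X)$ by a weak homotopy equivalence. The group of lattice isometries fixing $c_1$ is $W(E_6)$. These two spaces are the corresponding $W(E_6)$-covers of $\mathcal M$ and $B\mathrm{Symp}(X)$, and the theorem follows. ∎

## References

[ABL] D. Allcock, T. Basak, E. Looijenga, *The moduli space of cubic surfaces and its orbifold fundamental group*, arXiv:2610.16080.

[AKP] S. Anjos, J. Kędra, M. Pinsonnault, *Embeddings of symplectic balls into the complex projective plane*, arXiv:2307.00556.

[Al] D. Allcock, *Asphericity of moduli spaces via curvature*, J. Differential Geom. 55 (2000).

[Ar] V. I. Arnold, *Some remarks on symplectic monodromy of Milnor fibrations*, The Floer Memorial Volume, Birkhäuser, 1995.

[BT] C. Brav, H. Thomas, *Braid groups and Kleinian singularities*, Math. Ann. 351 (2011).

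[Bu] M. R. Buck, *Lagrangian spheres and cyclic quotient T-singularities*, arXiv:2509.18976.

[CPP] P. Chakravarthy, J. Payette, M. Pinsonnault, *J-tamed inflation via tame to compatible deformations*, arXiv:2403.19110.

[Ev] J. D. Evans, *Symplectic mapping class groups of some Stein and rational surfaces*, J. Symplectic Geom. 9 (2011).

[Gr] M. Gromov, *Pseudo holomorphic curves in symplectic manifolds*, Invent. Math. 82 (1985).

[GWX] W. Gong, Z. W. Wang, J. Xue, *Dynkin plumbing, Dehn twists and entropy production*, arXiv:2611.39272.

[Hi] R. Hind, *Lagrangian unknottedness in Stein surfaces*, Asian J. Math. 16 (2012).

[KS] M. Khovanov, P. Seidel, *Quivers, Floer cohomology, and braid group actions*, J. Amer. Math. Soc. 15 (2002).

[KSW] A. Keating, I. Smith, M. Wemyss, *Splitting symplectic monodromy*, SIGMA 22 (2026), 080.

[LLW] J. Li, T.-J. Li, W. Wu, *Symplectic Torelli groups of rational surfaces*, arXiv:2212.01873.

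[Lo] E. Looijenga, *Artin groups and the fundamental groups of some moduli spaces*, J. Topol. 1 (2008).

[MS] D. McDuff, D. Salamon, *J-holomorphic Curves and Symplectic Topology*, 2nd ed., AMS, 2012.

[No] M. Nori, *Zariski's conjecture and related problems*, Ann. Sci. École Norm. Sup. 16 (1983).

[Pi] H. Pinkham, *Deformations of algebraic varieties with $G_m$ action*, Astérisque 20 (1974).

[Ri] A. Ritter, *Deformations of symplectic cohomology and exact Lagrangians in ALE spaces*, Geom. Funct. Anal. 20 (2010).

[Se1] P. Seidel, *Symplectic automorphisms of* $T^*S^2$, arXiv:math/9803084.

[Se2] P. Seidel, *Lectures on four-dimensional Dehn twists*, Lecture Notes in Math. 1938, Springer, 2008.

[We] C. Wendl, *Holomorphic Curves in Low Dimensions*, Lecture Notes in Math. 2216, Springer, 2018.

[Wu] W. Wu, *Exact Lagrangians in $A_n$-surface singularities*, Math. Ann. 359 (2014).
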